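\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\ct}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\charge}{\operatorname{charge}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dem}{\operatorname{dem}}
\newcommand{\OPT}{\texttt{OPT}}

\title{Pin, Bisect and Conquer:\\ Approximating Minimum Bisection in Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsc{Minimum Bisection} asks for the lightest cut that divides a graph into two equal halves. Even in planar graphs, the best known approximation factor has been $O(\log n)$, and better guarantees required relaxing the balance condition. We give a deterministic $(1+\eps)$-approximation that returns an exact bisection and runs in quasi-polynomial time on every class of graphs excluding a fixed minor. The algorithm recurses on a distribution of balanced splits, each of which meets an optimal solution in a way that is either cheap to pay for or easy to guess. On the same graphs, and again in quasi-polynomial time, the method yields a $(1+\eps)$-approximation for Dasgupta's hierarchical clustering objective and a $(2+\eps)$-approximation for non-uniform \textsc{Sparsest Cut}. The last factor was previously known for planar graphs and for bounded treewidth, and it is optimal under the Unique Games Conjecture.
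\end{abstract}

\section{Introduction}

Dividing a graph into two equal parts with little weight between them is a basic step in circuit layout, parallel computing and clustering. The graphs in many of these applications are planar or close to planar, so it is natural to ask how well the problem can be solved when a minor is excluded.

\begin{definition}[\textsc{Minimum Bisection}]
Given a graph $G=(V,E)$ on $n$ vertices with edge weights $w$, find a set $S\subseteq V$ with $|S|=\lfloor n/2\rfloor$ that minimizes the weight of the edges between $S$ and $V\setminus S$.
\end{definition}

Feige and Krauthgamer~\cite{FK02} gave an $O(\log n)$-approximation for planar and minor-free graphs, and R\"acke~\cite{Rac08} later obtained the same factor for all graphs. Fox, Klein and Mozes~\cite{FKM15} found a polynomial-time \emph{bicriteria} scheme for planar graphs: its cut costs at most $1+\eps$ times the optimum, but the sides may be unbalanced by $\eps n$ vertices. To our knowledge, no factor $o(\log n)$ was known for exact bisections of planar graphs, even in quasi-polynomial time, and no bicriteria scheme was known for general minor-free graphs.

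Balanced splits also appear in the ``bisect and conquer'' method of Ahmadian, Chatziafratis, Epasto, Lee, Mahdian, Makarychev and Yaroslavtsev~\cite{ACE20} for the Moseley--Wang clustering objective. They commit to a balanced split at the top and then treat each side separately. To show that this commitment is affordable, they cut the optimal tree into sets of restricted size and construct a distribution over bisections that damages the edges in these sets at a controlled rate. Such a split can lose a constant fraction of the optimum, which is acceptable for their maximization problem. A scheme for a minimization problem needs a split whose damage is a vanishing fraction of the optimal \emph{cut}, however light that cut is. We show that minor-free graphs have a distribution over such splits, and that it can be computed without knowing the optimum.

\medskip
\noindent{\bf Contributions:}
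We give a quasi-polynomial time approximation scheme for \textsc{Minimum Bisection} on edge-weighted $K_h$-minor-free graphs, with no violation of balance (Theorem~\ref{thm:main}). Planar graphs are the case $h=5$. In particular, the problem is not APX-hard on any minor-free class, unless NP has quasi-polynomial time algorithms. The same theorem covers partitions into several parts of prescribed sizes.

Two further results follow. Cutting the optimal tree into sets of restricted size, as in~\cite{ACE20} but at many scales, reduces hierarchical clustering to such partitions, and gives a scheme for Dasgupta's objective (Theorem~\ref{thm:hc}). A linear program over our splits gives a $(2+\eps)$-approximation for non-uniform \textsc{Sparsest Cut} (Theorem~\ref{thm:sc}). This extends the planar result of Cohen-Addad, Gupta, Klein and Li~\cite{CGKL21} to every excluded minor. Table~\ref{tab:result} compares these bounds with earlier ones. We stress that our running times are quasi-polynomial; we do not obtain these factors in polynomial time.

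\begin{table}[!ht]
\centering
\begin{tabular}{|l||c|c|c|}
\hline
 & Planar, earlier & $K_h$-minor-free, earlier & This paper\\ \hline
\textsc{Minimum Bisection} & $O(\log n)$ \cite{FK02} & $O(\log n)$ \cite{Rac08} & $\mathbf{1+\eps}$ $^\dagger$\\ \hline
Dasgupta's objective & $O(1)$ \cite{KPR93,CC17} & $O_h(1)$ \cite{KPR93,CC17} & $\mathbf{1+\eps}$ $^\dagger$\\ \hline
\textsc{Sparsest Cut} & $2+\eps$ $^\dagger$ \cite{CGKL21} & $O_h(\sqrt{\log n})$ \cite{Rao99} & $\mathbf{2+\eps}$ $^\dagger$\\ \hline
\end{tabular}
\caption{\label{tab:result}Approximation factors. A dagger marks quasi-polynomial time. The last column holds for every fixed $h$.}
\end{table}

\noindent{\bf Further Related Work:}
Guessing the few places where an optimal solution meets a separator, and paying to simplify the rest, is the approach of the classical schemes for the traveling salesman problem~\cite{Aro98,AGKKW98}. The closest precedent for cuts is~\cite{CGKL21}, which patches a cycle in the planar dual and then optimizes over a family of decompositions. Our argument uses no embedding or duality. Guessing the solution edges inside a sparse layer also appears in subexponential parameterized algorithms~\cite{MMNT22,BLLSX22}.

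Our separator routine is a weighted version of the procedures of Alon, Seymour and Thomas~\cite{AST90} and of Plotkin, Rao and Smith~\cite{PRS94}. We turn it into a distribution by multiplicative weights~\cite{AHK12}, in the spirit of~\cite{Rac08}. The rounding in Section~\ref{sec:sc}, including the source of the factor $2$, is that of Gupta, Talwar and Witmer~\cite{GTW13} for bounded treewidth. In Section~\ref{sec:hc}, the shifted scales resemble those of Sitters~\cite{Sit14} for minimum latency. Trees of constant size were used for the maximization objectives of hierarchical clustering in~\cite{VCC21}.

\medskip
\noindent{\bf Organization:}
Section~\ref{sec:prelim} fixes notation. The scheme for bisection is in Section~\ref{sec:main}. Sections~\ref{sec:hc} and~\ref{sec:sc} treat hierarchical clustering and \textsc{Sparsest Cut}, and Section~\ref{sec:concl} lists open questions.

\section{Preliminaries}\label{sec:prelim}

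Throughout, $G=(V,E,w)$ is a simple $K_h$-minor-free graph on $n$ vertices, with $h\ge 3$ given. The weights are positive integers written in binary, and $w(F)=\sum_{e\in F}w_e$. We write $E(U)$ for the set of edges with both ends in $U$, and $N$ for the length of the input. The accuracy $\eps\in(0,1)$ is rational. We set
\[
L=\lceil\log_2(n+1)\rceil,\qquad C=4h^2L.
\]

\begin{definition}[Partition cost]\label{def:cost}
Let $A$ be a symmetric $k\times k$ matrix with zero diagonal and all other entries in $[1,B]$. A coloring $\chi:V\to[k]$ has
\[
\cost(\chi)=\sum_{uv\in E}w_{uv}\,A(\chi(u),\chi(v)).
\]
Its \emph{profile} is the vector $(|\chi^{-1}(1)|,\dots,|\chi^{-1}(k)|)$, and $F_\chi$ is its set of bichromatic edges.
\end{definition}

Observe that $w(F_\chi)\le\cost(\chi)$. \textsc{Minimum Bisection} is the case $k=2$, $B=1$, with profile $(\lfloor n/2\rfloor,\lceil n/2\rceil)$.

\begin{definition}[Separator]\label{def:sep}
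Let $H$ be a subgraph of $G$ with $n_H\ge2$ vertices. A \emph{separator} of $H$ is a pair $(X,D)$, where $X$ is a forest in $H$ with fewer than $h$ trees and $D\subseteq E(H)$, such that every component of $H-V(X)-D$ has at most $n_H/2$ vertices.
\end{definition}

The forest may contain a large fraction of the vertices. We will control only its number of bichromatic edges.

\medskip
\noindent\textsc{Region Growing}: Suppose that the edges of a subgraph also have lengths $y_e>0$. For a vertex set $Z$ of this subgraph, let $\partial Z$ be the set of its edges with exactly one end in $Z$. Let $\vol(Z)$ be the sum of $w_ey_e$ over its edges with at least one end in $Z$.

\begin{fact}[\cite{LR99,GVY96}]\label{fact:grow}
Suppose that $\sum_e w_ey_e\le Y$ and $Y,\Lambda>0$. For every vertex $v$ there is a radius $r\in[0,\Lambda)$ such that the ball $Z_r=\{u:\dist_y(v,u)\le r\}$ satisfies
\[
w(\partial Z_r)\le \frac{L}{\Lambda}\Big(\frac Yn+\vol(Z_r)\Big).
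\]
\end{fact}
\begin{proof}
Let $d_e$ be the distance from $v$ to the nearer end of $e$, and put
\[
f(r)=\frac Yn+\sum_e w_e\min\{y_e,\max\{0,r-d_e\}\}.
\]
This function is continuous and piecewise linear. Its right derivative is at least $w(\partial Z_r)$, and $f(r)\le Y/n+\vol(Z_r)$. If no radius works, then $\ln f$ grows by more than $L$ on $[0,\Lambda]$. This contradicts $f(\Lambda)/f(0)\le n+1$.
\end{proof}

There are at most $n$ distinct balls around $v$, so a suitable one is found in polynomial time.

\section{$(1+\eps)$ approximation for Minimum Bisection}\label{sec:main}

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given $G$, $A$ and $\eps$, finds for every profile a coloring with exactly that profile whose cost is at most $1+\eps$ times the minimum for that profile. Its running time is $N^{O(k+h^2B\eps^{-1}\log^3N)}$. In particular, \textsc{Minimum Bisection} on $K_h$-minor-free graphs has a $(1+\eps)$-approximation in time $N^{O(h^2\eps^{-1}\log^3N)}$.
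\end{theorem}

\noindent{\bf Remark:} The analysis never changes the color of a vertex in the optimal solution. It only pays for some edges that this solution may not cut. This is why the sizes are preserved exactly.

\subsection{Overview of the proof}

\paragraph{Step 1:} For any lengths on the edges, we find a separator $(X,D)$ in which $X$ is short and $D$ is light (Lemma~\ref{lem:sep}). This is the only step that uses the excluded minor.

\paragraph{Step 2:} By adapting the lengths, we obtain a distribution over separators with $w(D)\le2\theta$ in which each edge $e$ lies in $X$ with probability at most $2Cw_e/\theta$ (Lemma~\ref{lem:dist}). Here $\theta$ is a free parameter.

\paragraph{Step 3:} Take $\theta$ to be a small fraction of the weight of the optimal cut. Then $D$ is negligible, and some forest in the distribution has only polylogarithmically many bichromatic edges. So we can guess the colors of \emph{all} vertices of that forest, which we call \emph{pinning} them (Proposition~\ref{prop:split}).

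\paragraph{Step 4:} After pinning $X$ and paying for $D$, the remaining components interact only through the profile. We recurse on them to depth $L$ and combine the results by dynamic programming (Lemma~\ref{lem:exec}).

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{algorithm}[h]
\caption{\textsc{Separator}}\label{alg:sep}
\begin{algorithmic}[1]
\State \textbf{input:} A subgraph $H$ with $n_H\ge2$, lengths $y_e>0$, and $\theta>0$.
\State If no component of $H$ has more than $n_H/2$ vertices, return $(\emptyset,\emptyset)$.
\State Let $R$ be the vertex set of the largest component.
\State Set $Y\gets\sum_{e\in E(H)}w_ey_e$, \ $\Lambda\gets2LY/\theta$, \ $\cX\gets\emptyset$, \ $D\gets\emptyset$.
\Loop
\State Remove from $\cX$ every tree that has no neighbor in $R$.
\If{two vertices of $R$ are at distance at least $2\Lambda$ in $H[R]$}
\State Let $v$ be one of the two whose open $\Lambda$-ball in $H[R]$ has at most $n_H/2$ vertices.
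\State Let $Z$ be the ball around $v$ in $H[R]$ given by Fact~\ref{fact:grow}.
\State Add the edges between $Z$ and $R\setminus Z$ to $D$.
\Else
\State Choose any $v\in R$ and, for each tree of $\cX$, one of its neighbors in $R$.
\State Join $v$ to these neighbors along a shortest-path tree of $H[R]$ rooted at $v$.
\State Add the resulting tree to $\cX$, and let $Z$ be its vertex set.
\EndIf
\State If $H[R\setminus Z]$ has a component with more than $n_H/2$ vertices, make it the new $R$.
\State Otherwise return $(\bigcup\cX,D)$.
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:sep}
Algorithm~\ref{alg:sep} runs in polynomial time and returns a separator $(X,D)$ of $H$ with
\[
w(D)\le\theta\qquad\text{and}\qquad\sum_{e\in E(X)}y_e\le\frac{C}{\theta}\sum_{e\in E(H)}w_ey_e .
\]
\end{lemma}
\begin{proof}
If the loop is entered, then $H$ has an edge, so $Y,\Lambda>0$. In the first branch the two open balls are disjoint, so $v$ exists and $|Z|\le n_H/2$. Every iteration removes at least one vertex from $R$, so there are at most $n$ iterations.

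The following hold at the start of each iteration:
\begin{enumerate}
\item[(i)] $H[R]$ is connected and $|R|>n_H/2$.
\item[(ii)] The trees of $\cX$ are disjoint from $R$ and from each other, and any two of them are joined by an edge of $H$.
\item[(iii)] Every edge of $H$ that leaves $R$ either belongs to $D$ or ends in a tree of $\cX$.
\end{enumerate}
Property (i) is immediate. Property (ii) is preserved because a new tree lies in $R$ and contains a neighbor of every current tree. For (iii), removing a tree with no neighbor in $R$ does no harm. An edge that leaves the new $R$ either leaves the old $R$ or ends in $Z$. In the latter case it has been added to $D$, or $Z$ is the new tree.

Consider the last iteration. By (iii) and the treatment of $Z$, each component of $H-V(X)-D$ lies in one of three places: outside $R$, inside a ball $Z$, or inside a component of $H[R\setminus Z]$. In every case it has at most $n_H/2$ vertices.

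The trees of $\cX$ are always the branch sets of a clique minor, so there are fewer than $h$ of them. Thus $(X,D)$ is a separator. Each tree was built from fewer than $h$ paths, each shorter than $2\Lambda$. Hence the total length of $X$ is at most $2h^2\Lambda=CY/\theta$.

Finally, at most $n$ balls are removed. An edge contributes to the volume of at most one of them, since afterwards it no longer lies inside $R$. Summing Fact~\ref{fact:grow} over the balls gives $w(D)\le(L/\Lambda)\cdot 2Y=\theta$.
\end{proof}

We now remove the dependence on the lengths.

\begin{lemma}\label{lem:dist}
Let $H$ be a subgraph of $G$ with $m\ge1$ edges, and let $\theta>0$. In polynomial time one can compute a list of $m$ separators $(X,D)$ of $H$, each with $w(D)\le2\theta$, such that a uniformly random member of the list satisfies
\[
\Pr[e\in E(X)]\le\frac{2Cw_e}{\theta}\qquad\text{for every }e\in E(H).
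\]
\end{lemma}
\begin{proof}
The edges with $w_e\le\theta/m$ have total weight at most $\theta$. Delete them from $H$ and include them in every set $D$. They lie in no forest, so the bound holds for them.

For each remaining edge let $\delta_e=\theta/(mw_e)<1$, and start with $p_e=1$. Repeat the following $m$ times. Run Algorithm~\ref{alg:sep} with lengths $y_e=p_e/w_e$, record its output $(X,D)$, and multiply $p_e$ by $1+\delta_e$ for every $e\in E(X)$.

In each round we have $\sum_ew_ey_e=\sum_ep_e$. By Lemma~\ref{lem:sep}, the round increases $\sum_ep_e$ by
\[
\sum_{e\in E(X)}\delta_ep_e=\frac\theta m\sum_{e\in E(X)}y_e\le\frac Cm\sum_ep_e .
\]
So at the end $\sum_ep_e\le m\exp(C)$. Suppose that $e$ lies in $m_e$ of the forests. Since $1+\delta\ge2^\delta$ for $\delta\in[0,1]$, we have $p_e\ge2^{\delta_em_e}$. Therefore
\[
\delta_em_e\le\log_2m+C/\ln 2\le2C,
\]
where we used $\log_2m\le2L\le C/2$. This is the inequality $m_e/m\le2Cw_e/\theta$.
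\end{proof}

\begin{definition}[Split]
A \emph{split} of a nonempty set $U\subseteq V$ consists of a set $S\subseteq U$, a coloring $\sigma:S\to[k]$, and a partition of $U\setminus S$ into \emph{parts} of size at most $|U|/2$. The split \emph{pins} each $v\in S$ to the color $\sigma(v)$, and \emph{severs} the edges that join different parts. It \emph{agrees} with a coloring $\chi$ if $\sigma=\chi|_S$.
\end{definition}

\begin{proposition}\label{prop:split}
Let $\gamma\in(0,1)$ and $q=\lceil8C/\gamma\rceil$. For every nonempty $U\subseteq V$ one can compute, in time $N^{O(q)}$, a list of splits of $U$ with the following property. For every coloring $\chi$, some split in the list agrees with $\chi$ and severs edges of total weight at most $\gamma\, w(F_\chi\cap E(U))$.
\end{proposition}
\begin{proof}
If $|U|=1$, list the $k$ ways to pin the vertex. If $|U|\ge2$ and $E(U)=\emptyset$, list the split that pins nothing and has singleton parts.

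Otherwise let $H=G[U]$. For each $j=0,\dots,\lfloor\log_2w(E(U))\rfloor$, apply Lemma~\ref{lem:dist} with $\theta_j=\gamma2^{j-1}$. For each resulting separator $(X,D)$, take $S=V(X)$ and let the parts be the components of $H-S-D$. Every severed edge then belongs to $D$. List this split with every coloring $\sigma$ of $S$ under which at most $q$ edges of $X$ are bichromatic.

Such a coloring is determined by its bichromatic edges in $X$, together with the colors of the fewer than $q+h$ subtrees that remain when these edges are removed. So there are at most $n^qk^{q+h}$ choices of $\sigma$. As $h\le q$ and $k\le N$, the whole list is produced in time $N^{O(q)}$.

Now fix $\chi$ and let $\ell=w(F_\chi\cap E(U))$. If $\ell=0$, take any separator for $j=0$. Its forest has no bichromatic edge. Also $w(D)\le\gamma<1$, so $D$ is empty.

If $\ell\ge1$, take $j=\lfloor\log_2\ell\rfloor$, so that $\gamma\ell/4<\theta_j\le\gamma\ell/2$. Every separator for this $j$ has $w(D)\le\gamma\ell$. For a random one,
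\[
\mathbb E\,|E(X)\cap F_\chi|\le\frac{2C\ell}{\theta_j}<\frac{8C}{\gamma}\le q .
\]
So some forest has at most $q$ bichromatic edges, and the restriction of $\chi$ to it was listed.
\end{proof}

From now on let $\gamma=\eps/(BL)$. The \emph{search tree} has two kinds of nodes, which alternate. Its root is the \emph{set node} $V$. The children of a set node $U$ are \emph{split nodes}, one for each split of $U$ listed in Proposition~\ref{prop:split}. The children of a split node are its parts, which are set nodes. Nodes with different ancestors are distinct, even when they carry the same set.

Since sizes halve, there are at most $L$ levels of split nodes. The search tree therefore has size
\[
N^{O(qL)}=N^{O(h^2B\eps^{-1}\log^3N)},
\]
and it can be built within this time.

An \emph{execution} starts at the root, selects one split at each set node that it reaches, and continues into all parts of that split. It pins every vertex exactly once, so it defines a coloring.

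For a split node $\nu$, let $U_\nu$, $S_\nu$ and $D_\nu$ be the set it splits, its pinned vertices and its severed edges. Let $E_\nu$ be the set of edges that have one end in $S_\nu$ and the other end pinned by $\nu$ or by an ancestor of $\nu$. The colors $\sigma(u),\sigma(v)$ of both ends of such an edge are determined by the node $\nu$. Define
\[
\charge(\nu)=B\,w(D_\nu)+\sum_{uv\in E_\nu}w_{uv}\,A(\sigma(u),\sigma(v)).
\]
The charge of an execution is the sum of the charges of its split nodes.

\begin{lemma}\label{lem:exec}
The charge of every execution is at least the cost of its coloring. Conversely, every coloring $\chi$ is defined by some execution of charge at most $(1+\eps)\cost(\chi)$.
\end{lemma}
\begin{proof}
Fix an execution with coloring $\chi$, and an edge $uv$. Let $\nu$ be the lowest split node of the execution with $u,v\in U_\nu$.

If $\nu$ pins neither end, then it severs the edge, and the ends are later pinned at incomparable nodes. The edge is charged $Bw_{uv}$ once, and this is at least its true cost. If $\nu$ pins one end, then the other is pinned at $\nu$ or below it. The edge is never severed, and it is charged its true cost once, at the node where its second end is pinned. Hence
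\begin{equation}\label{eq:charge}
\cost(\chi)\le\sum_\nu\charge(\nu)\le\cost(\chi)+B\sum_\nu w(D_\nu),
\end{equation}
where the sums run over the split nodes of the execution.

Given $\chi$, select at every set node the split guaranteed by Proposition~\ref{prop:split}. This execution defines $\chi$. The sets $U_\nu$ on one level are disjoint, so each level severs weight at most $\gamma\,w(F_\chi)$. The last term of~\eqref{eq:charge} is therefore at most $BL\gamma\,w(F_\chi)\le\eps\cost(\chi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For every node of the search tree and every profile of its vertex set, we compute the least charge of a partial execution that starts at this node and has this profile. At a set node we take the minimum over its children. At a split node $\nu$ we start from $\charge(\nu)$ and the profile of the pinned vertices. We then incorporate the children one at a time, minimizing over all ways to write a profile as a sum of two profiles.

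There are at most $(n+1)^k$ profiles per node, which gives the stated running time. By Lemma~\ref{lem:exec}, the cheapest execution with a given profile defines a coloring that costs at most $1+\eps$ times the minimum for that profile.
\end{proof}

\section{$(1+\eps)$ approximation for Hierarchical Clustering}\label{sec:hc}

A hierarchical clustering is a rooted tree $\ct$ with leaf set $V$. For an edge $e$, let $|\ct(e)|$ be the number of leaves of the smallest subtree that contains both ends of $e$. Dasgupta's objective~\cite{Das16} is to minimize $\sum_ew_e|\ct(e)|$. Any tree can be refined to a binary one without increasing this sum, so we allow arbitrary degrees.

\begin{theorem}\label{thm:hc}
For every fixed $\eps>0$, Dasgupta's objective on $K_h$-minor-free graphs has a deterministic $(1+\eps)$-approximation in time $N^{O_\eps(h^2\log^3N)}$.
\end{theorem}

Fix an optimal tree $\ct^*$ and let $s_e=|\ct^*(e)|$, so that $\OPT=\sum_ew_es_e$. Let $b=\lceil1/\eps\rceil$. We first show how to build the portion of a hierarchy between two sizes whose ratio is at most $2^b$.

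\begin{lemma}\label{lem:band}
Let $1\le t<t'\le2^bt$, and let $U\subseteq V$ have at most $t'$ vertices. In time $N^{O_\eps(h^2\log^3N)}$ one can find a hierarchy on $U$ whose bottom clusters have at most $t$ vertices each, and for which
\[
\sum_{e}w_e\,c_e\le(1+\eps)^2\sum_{e\in E(U):\ s_e>t}w_e\min\{s_e,t'\}.
\]
The left sum is over the edges between different bottom clusters, and $c_e$ is the size of the smallest cluster that contains both ends of $e$.
\end{lemma}
\begin{proof}
Put $z_i=t(1+\eps)^i$, and let $r$ be the least integer with $z_r\ge t'$. Then $r=O(\eps^{-2})$. Call a sequence of partitions $P_0,\dots,P_r$ of $U$ \emph{admissible} if
\begin{itemize}
\item each partition refines the next, and $P_r=\{U\}$;
\item every set of $P_i$ has at most $z_i$ vertices.
\end{itemize}
The \emph{level} of an edge is the least $i$ for which both of its ends lie in one set of $P_i$. The \emph{price} of the sequence is the sum of $w_ez_i$ over the edges $e$ of level $i\ge1$. An admissible sequence is a hierarchy of the required kind, and its price bounds the left side of the inequality.

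For $i<r$, cut $\ct^*$ into its maximal subtrees with at most $z_i$ leaves, and let $P_i$ be the partition that they induce on $U$. With $P_r=\{U\}$ this sequence is admissible. Edges with $s_e\le t$ have level $0$. An edge of level $i\ge1$ satisfies $z_{i-1}<\min\{s_e,t'\}$. So the price is at most
\[
(1+\eps)\sum_{e\in E(U):\ s_e>t}w_e\min\{s_e,t'\}.
\]

As long as two sets of some $P_i$ lie in the same set of $P_{i+1}$ and their union has at most $z_i$ vertices, merge them. This preserves admissibility and raises no level. Afterwards, inside each set of $P_{i+1}$, at most one set of $P_i$ has size at most $z_i/2$. Since $z_{i+1}\le2z_i$, each set of $P_{i+1}$ consists of at most four sets of $P_i$.

A sequence of this form is a coloring of $U$ by words in $\{1,2,3,4\}^r$, where the sets of $P_i$ correspond to the prefixes of length $r-i$. Admissibility depends only on the profile of the coloring. For distinct words whose longest common prefix has length $r-i$, let the entry of $A$ be $(1+\eps)^i$. Then the price equals $t$ times the cost in Definition~\ref{def:cost}, with $k=4^r$ and $B\le2^{b+1}$. Apply Theorem~\ref{thm:main} to $G[U]$, and keep the cheapest output with an admissible profile.
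\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hc}]
For a shift $a\in\{1,\dots,b\}$, let $t_0=1$ and $t_j=2^{a+(j-1)b}$ for $j\ge1$. Start with $U=V$ and the least $j$ for which $t_j\ge n$. Apply Lemma~\ref{lem:band} with $(t,t')=(t_{j-1},t_j)$, and recurse on each bottom cluster with $j-1$ in place of $j$. After the calls with $j=1$, all clusters are singletons.

The sets $U$ handled with the same $j$ are disjoint. The cost of the resulting tree is therefore at most
\[
(1+\eps)^2\sum_ew_e\sum_{j\ge1:\ t_{j-1}<s_e}\min\{s_e,t_j\}
=(1+\eps)^2\sum_ew_e\Big(s_e+\sum_{j\ge1:\ t_j<s_e}t_j\Big).
\]
Each power $2^i$ with $i\ge1$ occurs as some $t_j$ for exactly one shift. So the innermost sum averages at most $2s_e/b\le2\eps s_e$ over the shifts. Trying all shifts gives a tree of cost at most $(1+\eps)^2(1+2\eps)\OPT$, and rescaling $\eps$ completes the proof.
\end{proof}

\section{$(2+\eps)$ approximation for Sparsest Cut}\label{sec:sc}

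In non-uniform \textsc{Sparsest Cut} we are also given demands $\dem(u,v)\ge0$ on arbitrary pairs of vertices, not all zero. The demands need not respect the excluded minor. For $\chi:V\to\{1,2\}$, let $\dem(\chi)$ be the total demand of the pairs that $\chi$ separates. The goal is to minimize $w(F_\chi)/\dem(\chi)$.

\begin{theorem}\label{thm:sc}
Non-uniform \textsc{Sparsest Cut} on $K_h$-minor-free graphs has a deterministic $(2+\eps)$-approximation in time $N^{O(h^2\eps^{-1}\log^3N)}$.
\end{theorem}

\noindent{\bf Remark:} Under the Unique Games Conjecture, a proof of which was recently announced~\cite{Ope26}, for every $\eps>0$ there is a constant $\tau$ such that a $(2-\eps)$-approximation on graphs of treewidth $\tau$ is NP-hard~\cite{GTW13}. Such graphs exclude $K_{\tau+2}$. So no constant below $2$ is achievable for all fixed $h$, unless NP has quasi-polynomial time algorithms.

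\begin{proof}
If some positive demand joins different components of $G$, the optimum is $0$ and is easy to find. Assume otherwise, and build the search tree with $k=2$ and $B=1$.

Say that a pair $\{u,v\}$ \emph{ends at} a split node $\nu$ if $u,v\in U_\nu$ but no part of $\nu$ contains both. In every execution, each pair ends at exactly one node.

\emph{The linear program.} There is a variable $x_0\ge0$, and a variable $x_\nu\ge0$ for each split node. At every set node, the variables of its children must sum to the variable of its parent, where $x_0$ plays this role at the root. For $u\in U_\nu$, let $p_\nu(u)$ be the sum of $x_{\nu'}$ over the nodes $\nu'$ that pin $u$ to color $1$ and are equal to or below $\nu$. For each pair that ends at $\nu$ there is a variable $z_\nu(u,v)$ with
\[
0\le z_\nu(u,v)\le\min\big\{p_\nu(u)+p_\nu(v),\ 2x_\nu-p_\nu(u)-p_\nu(v)\big\}.
\]
We require $\sum\dem(u,v)\,z_\nu(u,v)=1$, where the sum is over all nodes and the pairs that end at them. We minimize $\sum_\nu x_\nu\charge(\nu)$, and denote the minimum by $\varphi$.

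Take an optimal cut $\chi^*$ and its execution from Lemma~\ref{lem:exec}. Set $x_0$ and the variables of the nodes of this execution to $1/\dem(\chi^*)$, and the other $x_\nu$ to $0$. At a node of the execution, the upper bound on $z_\nu(u,v)$ equals $x_\nu$ if $\chi^*$ separates the pair, and $0$ otherwise. Setting each $z_\nu(u,v)$ to its upper bound gives a feasible solution. Hence $\varphi\le(1+\eps)\OPT$.

\emph{Rounding.} Take an optimal solution. It has $x_0>0$, since otherwise all variables vanish. Sample an execution from the top down: at each set node reached, independently select a child $\nu$ with probability proportional to $x_\nu$. Then $\nu$ is selected with probability $x_\nu/x_0$. By Lemma~\ref{lem:exec}, the resulting coloring $\chi$ satisfies
\[
\mathbb E\,w(F_\chi)\le\varphi/x_0 .
\]

Condition on selecting a node $\nu$ at which $\{u,v\}$ ends. The two vertices receive color $1$ with probabilities $\alpha=p_\nu(u)/x_\nu$ and $\beta=p_\nu(v)/x_\nu$. These events are independent, because either one vertex is pinned by $\nu$ or the two lie in different parts. The pair is therefore separated with probability
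\[
\alpha+\beta-2\alpha\beta\ \ge\ \tfrac12\min\{\alpha+\beta,\ 2-\alpha-\beta\}\ \ge\ \frac{z_\nu(u,v)}{2x_\nu}.
\]
For $\alpha+\beta\le1$, the first inequality follows from $2\alpha\beta\le(\alpha+\beta)^2/2$. The other case follows by exchanging the two colors. Summing over nodes and pairs gives
\[
\mathbb E\dem(\chi)\ge\frac1{2x_0}.
\]

By our initial assumption, a cut that separates positive demand has positive weight, so $\varphi>0$. Consequently
\[
\mathbb E\big[w(F_\chi)-2(1+\eps)\varphi\,\dem(\chi)\big]<0 .
\]
Given the selections made so far, the probability that any pair is separated can be computed from $x$ as above. The method of conditional expectations therefore finds a coloring for which the bracket is negative. This coloring has $\dem(\chi)>0$ and ratio below $2(1+\eps)^2\OPT$. All steps take time polynomial in $N$ and the size of the search tree. Rescaling $\eps$ completes the proof.
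\end{proof}

\section{Conclusion}\label{sec:concl}

A minor-free graph has a short list of balanced splits, one of which fits any given cut at negligible extra cost. Recursing on these splits gives quasi-polynomial time approximation schemes for \textsc{Minimum Bisection} and for Dasgupta's objective, and a $(2+\eps)$-approximation for non-uniform \textsc{Sparsest Cut}. The main remaining question is whether these factors can be reached in polynomial time. For exact bisections of planar graphs, even a constant factor in polynomial time would be of interest.

\end{document}
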